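\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\E}{\mathrm{E}}
\newcommand{\Prob}{\mathrm{P}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Cov}{\operatorname{Cov}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\title{The location of every eigenvalue of general sample covariance matrices: a Bernstein inequality for the whole spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

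\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a $d\times d$ Hermitian matrix formed by adding independent, or locally dependent, centered random matrices to an arbitrary deterministic one. Suppose that the summands have Frobenius norm at most $L$ and that the sum of their covariances has norm $v^2$. We prove that, with high probability, every ordered eigenvalue of $X$ is within
$O(v\sqrt{\log d}+L\log d\sqrt{\log\log d})$
of the corresponding quantile of a law determined by the mean and covariance of $X$. Nothing is assumed about this law, and the bound is optimal up to a power of $\log\log d$. We deduce that all eigenvalues of a sample covariance matrix $\frac1nYY^*$ approach their classical locations when the data have arbitrary bounded linear dependence across both variables and observations. This includes the absence of eigenvalues outside the support, exact separation and the Bai--Yin law. The moment conditions are sharp, both for convergence in probability and for almost sure convergence of triangular arrays. Nonlinear random fields are also covered.
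\end{abstract}

\section{Introduction}

\subsection{Background and motivation}

Let $Y$ be a $p\times n$ data matrix and $S_n=\frac1nYY^*$. When $p$ is comparable to $n$, the Marchenko--Pastur theorem \cite{MP,Sil} describes the empirical distribution of the eigenvalues of $S_n$. It allows $o(n)$ eigenvalues to be anywhere, whereas principal component analysis, signal detection and the inversion of $S_n$ depend on individual eigenvalues. One would like to know where the $j$-th eigenvalue is, for every $j$, under assumptions that dependent data can satisfy.

For matrices with i.i.d.\ entries the extreme eigenvalues were located in \cite{YBK,BY}. For $Y=\Sigma^{1/2}\mathbf X$, where $\mathbf X$ has i.i.d.\ entries, Bai and Silverstein \cite{BS98,BS99} proved that no eigenvalue falls in a gap of the deterministic law and that the expected number of eigenvalues lies on each side of the gap. Separable and noncentral models are treated in \cite{PS,BHSZ}, and the extreme eigenvalues for isotropic columns with dependent coordinates in \cite{CT}. Our starting point is the paper of Yin \cite{Yin}. Motivated by time series, it excludes eigenvalues from the gaps when $Y=\mathbf B\mathbf X$, where $\mathbf B$ has any number of columns and the entries of $\mathbf X$ have $6+\delta$ moments. In that model the observations are still independent. For linear processes in time, the limiting spectral distribution is studied in \cite{LAP}.

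Two later theories go further in different directions. Local laws locate eigenvalues very precisely, for independent columns with concentrated quadratic forms \cite{FMPW,MM} and for entries with decaying correlations \cite{AEKS}. They require moments of all orders, together with regularity of the deterministic law or a lower bound on the covariance.

The theory of sharp matrix concentration needs no such regularity. Let $X$ be a Hermitian sum of independent matrices of operator norm at most $R$, with $\sigma^2=\|\E(X-\E X)^2\|$ and $v^2=\|\Cov X\|$. By \cite{BBvH,BvH,BCSvH}, the Hausdorff distance between the spectrum of $X$ and that of its free model is, with high probability, at most of order
\begin{equation}\label{eq:old}
v^{1/2}\sigma^{1/2}(\log d)^{3/4}+R^{1/3}\sigma^{2/3}(\log d)^{2/3}+R\log d .
\end{equation}
Recent developments include a Fock space approach \cite{BKNPW}, comparison theorems for extreme eigenvalues \cite{Tr26}, and an extension to nonlinearly correlated entries \cite{BDM}. The estimate \eqref{eq:old} concerns the spectrum as a set, and it grows with the total noise level $\sigma$. For a data matrix with bounded innovations, $\sigma\asymp1$ and $v,R\asymp n^{-1/2}$, so it is of order $n^{-1/6}$ up to logarithms.

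We prove an inequality that locates every ordered eigenvalue, does not involve $\sigma$, and allows locally dependent summands. In the example just given its error is $n^{-1/2}$ up to logarithms.

\subsection{The model and main results}

We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_F$ for the Frobenius norm and $\tr$ for the unnormalized trace. For a matrix $M$, $\Re M=(M+M^*)/2$ and $\Im M=(M-M^*)/(2i)$. Scalars are identified with multiples of $I$.

Let $\HH$ be the real Hilbert space of $d\times d$ Hermitian matrices, with inner product $\tr AB$. For $A\in\HH$, let $A\otimes A$ be the operator $B\mapsto\tr(AB)A$ on $\HH$. The covariance of a random element of $\HH$ is $\Cov X=\E[(X-\E X)\otimes(X-\E X)]$. For a symmetric operator $\cT=\sum_lt_lA_l\otimes A_l$ on $\HH$ and a complex matrix $M$, put
\[
\cT[M]=\sum_lt_lA_lMA_l .
\]
This is bilinear in $(\cT,M)$, and it satisfies $\cT[M]^*=\cT[M^*]$ and $\tr(M'\cT[M])=\tr(M\cT[M'])$.

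For $A\in\HH$, $\cK\ge0$ and $z\in\mathbb C^+$, the equation
\begin{equation}\label{eq:MDE}
M^{-1}=A-z-\cK[M],\qquad \Im M>0,
\end{equation}
has a unique solution, and $d^{-1}\tr M$ is the Stieltjes transform of a compactly supported probability measure $\mu_{A,\cK}$ (Lemma \ref{lem:free}). For a random $X\in\HH$ with eigenvalues $\lambda_1(X)\ge\dots\ge\lambda_d(X)$, let $\mu=\mu_{\E X,\Cov X}$ and define
\[
\gamma(u)=\inf\{x:\ d\cdot\mu((x,\infty))\le u\}\quad(0<u<d),\qquad
\Delta(X)=\max_{j\le d}\ \sup_{j-1<u<j}|\lambda_j(X)-\gamma(u)| .
\]
Thus $\Delta(X)$ is the $\infty$-Wasserstein distance between $\mu$ and the empirical spectral distribution of $X$. It dominates the Hausdorff distance between the spectrum of $X$ and the support of $\mu$.

The general model is $X=A_0+\sum_aZ_a$, where the sum is finite and $A_0\in\HH$ is deterministic. We assume:
\begin{itemize}
\item[(a)] There are independent random elements $\xi_1,\dots,\xi_m$ such that each $Z_a\in\HH$ is a function of $(\xi_k)_{k\in I_a}$. Each set $I_a$ has at most $D$ elements, and each $k$ belongs to at most $D$ of these sets.
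\item[(b)] $\E Z_a=0$, $\|Z_a\|_F\le L$, and $\|\sum_a\Cov Z_a\|\le v^2$.
\end{itemize}
Independent summands correspond to $D=1$. Our main result is the following.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that, under (a) and (b), for all $t\ge\log(8d)$,
\[
\Prob\Big(\Delta(X)>CD^5\big(v\sqrt t+Lt\sqrt{\log t}\,\big)\Big)\le e^{-t}.
\]
\end{thm}

\begin{remark}
For $D=1$, the quantity $v\sqrt t+Lt$ is the scalar Bernstein bound for a single linear statistic $\tr(BX)$ with $\|B\|_F=1$. Up to the factor $\sqrt{\log t}$, all eigenvalues obey this bound simultaneously, around locations that depend only on the first two moments of $X$.

Both terms are needed. Let $X$ be diagonal with i.i.d.\ centered entries of variance $v^2$, so that $\mu$ is the semicircle law on $[-2v,2v]$. If the entries are normalized sums of sufficiently many signs, then $L$ is negligible and $\lambda_1\sim v\sqrt{2\log d}$. If they are $L$ times centered $\mathrm{Bin}(d,1/d)$ variables, then $v\le L$ and $\lambda_1\sim L\log d/\log\log d$. So, at $t\asymp\log d$, the first term is sharp and the second is sharp within a factor $(\log\log d)^{3/2}$.
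\end{remark}

\begin{remark}
Assumption (b) bounds the summands in Frobenius norm, whereas \eqref{eq:old} needs only their operator norm. This costs nothing for the data matrices below, but for summands of large rank neither bound implies the other. We do not know whether $L$ can be replaced by the operator norm in Theorem \ref{thm:main}.
\end{remark}

We now turn to $S_n=\frac1nYY^*$, with
\[
Y=Y_0+\sum_kx_kP_k .
\]
Here $Y_0$ and the $P_k$ are deterministic complex $p\times n$ matrices, $Y_0$ is arbitrary, and the index set is finite or countable. For a constant $c_0$ we assume:
\begin{itemize}
\item[(c)] $p\le c_0n$, and $\|\sum_kz_kP_k\|_F^2\le c_0^2\sum_k|z_k|^2$ for all complex $z_k$.
\end{itemize}
The innovations $x_k$ may change with $n$, and they satisfy one of the following:
\begin{itemize}
\item[(d)] They are i.i.d.\ copies of a fixed complex variable $x$ with $\E x=0$ and $\E|x|^2=1$.
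\item[(e)] They are indexed by at most $c_0n^2$ points of $\mathbb Z^2$ and are centered functions of independent random elements $(\xi_l)_{l\in\mathbb Z^2}$. For some $q>4$, all $k$ and all integers $r\ge0$,
\[
\E|x_k|^q\le c_0,\qquad \big\|x_k-\E(x_k\mid\xi_l:|l-k|_\infty\le r)\big\|_{L^2}\le c_0e^{-r/c_0}.
\]
\end{itemize}

\begin{remark}
Under (d), the second part of (c) says only that the $pn\times pn$ covariance matrix of the entries of $Y$ has bounded norm. It covers the model of \cite{Yin}, separable and noncentral models, variance profiles, and all vector linear processes $y_t=\sum_l\Psi_l\mathbf x_{t-l}$ with bounded spectral density. The matrices $\Psi_l$ need not commute. Assumption (e) allows nonlinear and nonstationary innovations.
\end{remark}

Let $\mu$ be the law attached above to the Hermitian matrix
\begin{equation}\label{eq:dil}
X=\frac1{\sqrt n}\begin{pmatrix}0&Y\\Y^*&0\end{pmatrix},\qquad d=p+n .
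\end{equation}
The deterministic equivalent of $S_n$ is the probability measure $F_n$ on $[0,\infty)$ with $pF_n((y^2,\infty))=d\cdot\mu((y,\infty))$ for $y\ge0$. When $Y_0=0$, the solution of \eqref{eq:MDE} is block diagonal by uniqueness. The Stieltjes transform of $F_n$ is then $p^{-1}\tr G(z)$, where
\[
G=-z^{-1}\big(I+\tfrac1n\E[Y\underline GY^*]\big)^{-1},\qquad
\underline G=-z^{-1}\big(I+\tfrac1n\E[Y^*GY]\big)^{-1}.
\]
For $Y=\mathbf B\mathbf X$, this is the Marchenko--Pastur law with ratio $p/n$ and population covariance $\mathbf B\mathbf B^*$. Put
\[
\gamma_n(u)=\inf\{y:\ pF_n((y,\infty))\le u\},\qquad
\Delta_n=\max_{j\le p}\ \sup_{j-1<u<j}\Big|\sqrt{\lambda_j(S_n)}-\sqrt{\gamma_n(u)}\Big| .
\]

\begin{thm}\label{thm:lin}
Assume (c) and (d).
\begin{itemize}
\item[(i)] If $q\ge4$ and $y^q\Prob(|x|>y)\to0$ as $y\to\infty$, then $n^{1/2-2/q}\Delta_n\to0$ in probability.
\item[(ii)] If $\E|x|^6<\infty$, then $\Delta_n\to0$ almost surely, whatever the joint law of the data for different $n$.
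\item[(iii)] Conversely, let $Y$ be $n\times n$ with i.i.d.\ entries distributed as $x$. If $\Delta_n\to0$ in probability, then $y^4\Prob(|x|>y)\to0$. If the matrices for different $n$ are independent and $\Delta_n\to0$ almost surely, then $\E|x|^6<\infty$.
\end{itemize}
\end{thm}

\begin{thm}\label{thm:nonlin}
Under (c) and (e), $\Delta_n\le n^{2/q-1/2}(\log n)^{12}$ with probability tending to one.
\end{thm}

The classical statements are immediate from the definition of $\Delta_n$.

\begin{cor}
Under the hypotheses of Theorem \ref{thm:lin}(ii), the following hold almost surely.
\begin{itemize}
\item[(i)] Let $[a,b]$, $a>0$, be contained in an open interval that is disjoint from the support of $F_n$ for all large $n$. Then, for all large $n$, $S_n$ has no eigenvalue in $[a,b]$ and exactly $pF_n((b,\infty))$ eigenvalues above $b$.
\item[(ii)] Both $\sqrt{\lambda_1(S_n)}-\sqrt{\max\operatorname{supp}F_n}$ and $\sqrt{\lambda_p(S_n)}-\sqrt{\min\operatorname{supp}F_n}$ tend to $0$.
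\end{itemize}
Under the hypotheses of Theorem \ref{thm:lin}(i) or Theorem \ref{thm:nonlin}, the same conclusions hold in probability.
\end{cor}

\begin{remark}
The proof of Theorem \ref{thm:main} reveals the variables $\xi_k$ gradually. It follows the law $\mu_{A,\cK}$ associated with the conditional mean and covariance of $X$, by means of a potential that is nearly a supermartingale. The main obstacle is that the linearization of \eqref{eq:MDE} may be almost singular. Lemma \ref{lem:key} removes its inverse from the calculation exactly, even when the conditional covariance fluctuates. The remaining terms, including the third moments, are bounded through the imaginary part of \eqref{eq:MDE}.

Several ingredients are borrowed. Gradual revealing is the idea of stochastic localization \cite{El,CE}, and our chain is a discrete Fleming--Viot process \cite{FV}. Replacing the unrevealed randomness by its free model appears in \cite{WLZ} and underlies the characteristic flow method \cite{vSW}. The potential is modelled on the trace exponential method \cite{Tr12} and on Lehner's variational formula \cite{Le}. Lemma \ref{lem:short} is related to the band mass formula of \cite{AEK}.
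\end{remark}

Section \ref{sec:proofs} proves the theorems, and Section \ref{sec:lemmas} contains the lemmas used there. The letter $C$ denotes a constant whose value may vary. It is absolute in Section \ref{sec:main}. In the two subsections that follow, it may depend on $c_0$, $q$ and the law of $x$.

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:main}

We may assume that $L>0$, that $\|Z_a\|_F\le L$ everywhere, and that every $k$ belongs to some $I_a$. Set
\begin{equation}\label{eq:par}
\Lambda=2D^5L,\quad s_*=\lceil4t\rceil,\quad
\eps(s)^2=100D^5\Big(v^2e^{-s/2}+\frac{L^2t}{1+s}\Big),\quad
\eps_0=\eps(0),\quad \eta=\frac{\eps_0}{2d}.
\end{equation}

\subsubsection{Revealing the randomness gradually}

Take $h\in(0,1)$ with $h^{-2}$ an integer, and let $\ell_*=s_*/h^2$. We define random product measures $\nu_\ell=\prod_k\nu_{\ell,k}$ for $0\le\ell\le\ell_*$. The measure $\nu_0$ is the law of $(\xi_k)$. Given $\nu_0,\dots,\nu_\ell$, draw $\zeta\sim\nu_\ell$ and put
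\[
\nu_{\ell+1,k}=\nu_{\ell,k}+h(\delta_{\zeta_k}-\nu_{\ell,k}).
\]
Different coordinates evolve independently, and $(\nu_\ell)$ is a measure-valued martingale. At the end, draw $\xi\sim\nu_{\ell_*}$. Its unconditional law is $\nu_0$, so we may use it to realize $X$. Write $\nu(g)=\int g\,d\nu$ and define
\[
A_\ell=\nu_\ell(X),\qquad \cC_\ell=\Cov_{\nu_\ell}X,\qquad \cK_\ell=\cC_\ell+\eps(\ell h^2)^2\,I\otimes I .
\]

For a product measure $\nu$, let $\Pi_kg=\nu(g\mid\xi_k)-\nu(g)$ and $\Pi=\sum_k\Pi_k$. The $\Pi_k$ are mutually orthogonal projections in $L^2(\nu)$, and we apply them entrywise. With $\bar X=X-\nu(X)$, put
\begin{equation}\label{eq:aT}
\alpha=\Pi\bar X,\qquad \cT=\Pi(\bar X\otimes\bar X).
\end{equation}
Both have mean zero, and $\Cov_\nu\alpha\le\Cov_\nu X$.

Take $\nu=\nu_\ell$. Expanding the product that defines $\nu_{\ell+1}$ gives, for bounded $g$,
\[
\nu_{\ell+1}(g)=\nu(g)+h(\Pi g)(\zeta)+h^2g_2(\zeta)+O(h^3),
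\]
where $g_2$ is bounded and $\nu(g_2)=0$. Apply this to $\bar X$ and to $\bar X\otimes\bar X$. With $\eps$ and its derivative $\eps'$ evaluated at $\ell h^2$, we get
\begin{equation}\label{eq:incr}
\begin{aligned}
A_{\ell+1}&=A_\ell+h\alpha+h^2\alpha_2+O(h^3),\\
\cK_{\ell+1}&=\cK_\ell+h\cT+h^2\big(\cT_2-\alpha\otimes\alpha+2\eps\eps'\,I\otimes I\big)+O(h^3).
\end{aligned}
\end{equation}
Here $\alpha,\cT,\alpha_2,\cT_2$ are evaluated at $\zeta$ and have conditional mean zero. They, and the constants in the remainders, are bounded independently of $h$ and of $\nu_\ell$.

\subsubsection{A bound on the conditional covariance}

We show that the event
\[
\mathcal E=\{\|\cC_\ell\|\le\eps(\ell h^2)^2\text{ for all }\ell\le\ell_*\}
\]
has probability at least $1-e^{-2t}$.

The conditional mean of $\nu_{\ell+1,k}\times\nu_{\ell+1,k}$ is $(1-h^2)\,\nu_{\ell,k}\times\nu_{\ell,k}$ plus $h^2$ times the image of $\nu_{\ell,k}$ on the diagonal. By induction, two conditionally independent samples from $\nu_\ell$ have the following joint law: the first has law $\nu_0$, and the second is obtained by resampling each coordinate independently with probability $\delta=(1-h^2)^\ell$. If $g=\sum_Sg_S$ is the Hoeffding decomposition of a real function under $\nu_0$, it follows that
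\[
\E\operatorname{Var}_{\nu_\ell}g=\sum_S\big(1-(1-\delta)^{|S|}\big)\nu_0(g_S^2).
\]
For linear functionals of $Z_a$ or of $X$, only sets with $|S|\le D$ occur. Therefore
\begin{equation}\label{eq:decay}
\E\Cov_{\nu_\ell}Z_a\le De^{-\ell h^2}\Cov Z_a,\qquad \E\cC_\ell\le De^{-\ell h^2}\cC_0 .
\end{equation}

By greedy colouring, the indices $a$ split into at most $D^2$ classes, within each of which the sets $I_a$ are disjoint. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:col}
\cC_\ell\le D^2\sum_a\Cov_{\nu_\ell}Z_a .
\end{equation}
In particular $\|\cC_0\|\le D^2v^2$.

Fix a class and an integer $0\le s<s_*$, and let $\ell_0=s/h^2$. For $\ell\ge\ell_0$,
\[
\Cov_{\nu_\ell}Z_a\le Q_{a,\ell}:=\nu_\ell\big((Z_a-\nu_{\ell_0}Z_a)\otimes(Z_a-\nu_{\ell_0}Z_a)\big).
\]
Within the class, the $Q_{a,\ell}$ are independent for fixed $\ell$ and are martingales in $\ell\ge\ell_0$. They are nonnegative operators of norm at most $4L^2$ on a space of dimension $d^2$. By \eqref{eq:decay}, the sum of their means has norm at most $De^{-s}v^2$. The process
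\[
\tr\exp\Big(\frac{1+s}{8L^2}\sum_aQ_{a,\ell}\Big)
\]
is a submartingale, by convexity. Doob's inequality and Lemma \ref{lem:tropp}(i) show that, outside an event of probability $d^2e^{-6Dt}$,
\[
\max_{\ell_0\le\ell\le\ell_*}\Big\|\sum_aQ_{a,\ell}\Big\|\le\frac2{1+s}\big(e^{(1-s)/2}Dv^2+24DL^2t\big).
\]
We sum over the classes and use \eqref{eq:col} for $s\le\ell h^2\le s+1$. This gives $\|\cC_\ell\|\le\eps(\ell h^2)^2$ in that range. Hence
\begin{equation}\label{eq:E}
\Prob(\mathcal E^c)\le D^2s_*d^2e^{-6Dt}\le e^{-2t}.
\end{equation}

Moreover, \eqref{eq:decay} gives $\E\|X-A_{\ell_*}\|_F^2=\E\tr\cC_{\ell_*}\le D^3d^2v^2e^{-4t}$. By Markov's inequality, the event
\begin{equation}\label{eq:E2}
\mathcal E'=\{\|X-A_{\ell_*}\|\le\eps_0,\ \tr\cC_{\ell_*}\le\eps_0^2\}
\end{equation}
also has probability at least $1-e^{-2t}$.

\subsubsection{The potential}

For $B\in\HH$ and $\cK\ge0$, define the smoothed number of positive eigenvalues
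\begin{equation}\label{eq:N}
N(B,\cK)=d\int\Big(\frac12+\frac1\pi\arctan\frac y\eta\Big)\,\mu_{B,\cK}(dy).
\end{equation}
By Lemma \ref{lem:M}, $N$ is smooth, and it is increasing in $B$. Fix $1\le j\le d$, $\theta>0$ and $0<\kappa\le1$. Put $r=j-\frac14$ and
\[
f(A,\cK,B)=\frac{\tr e^{\theta(A-B)}}{r-N(B,\cK)}\,e^{\kappa\|B\|_F^2/2},\qquad
V(A,\cK)=\inf_{B:\,N(B,\cK)<r}f(A,\cK,B).
\]
The only purpose of $\kappa$ is to ensure that the infimum is attained.

Suppose that $N(A-y,\cK)\ge r$ for a real $y$. Then no admissible $B$ satisfies $B\ge A-y$, so $\lambda_1(A-B)>y$ for all of them. Since $r-N\le d$, we obtain
\begin{equation}\label{eq:Vlow}
N(A-y,\cK)\ge r\quad\Longrightarrow\quad V(A,\cK)\ge e^{\theta y}/d .
\end{equation}

All pairs $(A_\ell,\cK_\ell)$ lie in a compact convex set of pairs with $\cK\ge0$ that does not depend on $h$. There is a $y_0$ such that $N(A+y_0,\cK)\ge r$ and $N(A-y_0,\cK)\le r/2$ on this set. The second inequality gives $V\le V_{\max}$, with $V_{\max}$ independent of $\kappa$. The first gives $f\ge d^{-1}e^{-\theta y_0}e^{\kappa\|B\|_F^2/2}$, as in \eqref{eq:Vlow}. On $\{f\le V_{\max}\}$ the quantity $\kappa\|B\|_F^2$ is therefore bounded independently of $\kappa$. For fixed $\kappa$, it follows that $r-N$ is bounded away from zero there.

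Thus the infimum is attained, and every minimizer satisfies $\kappa B=O(\sqrt\kappa)$. For fixed $\kappa$, the minimizing triples lie in a compact subset of $\{N<r\}$, so Taylor expansions around them have uniform remainders. In the next step, $O(\cdot)$ is uniform in $h$, $\kappa$ and the state, while $O_\kappa(\cdot)$ may depend on $\kappa$. Both may depend on the model and on $t$ and $\theta$.

\subsubsection{One step of the chain}

Write $V_\ell=V(A_\ell,\cK_\ell)$. We claim that, whenever $\|\cC_\ell\|\le\eps^2$ with $\eps=\eps(\ell h^2)$,
\begin{equation}\label{eq:step}
\frac{\E(V_{\ell+1}\mid\nu_\ell)}{V_\ell}\le1+h^2\big(17\theta^2(\eps+\Lambda)^2+\theta\Lambda+2\theta|\eps'|\big)+O(\sqrt\kappa\,h^2)+O_\kappa(h^3).
\end{equation}

Fix $\nu_\ell$ and write $A,\cC,\cK$ for $A_\ell,\cC_\ell,\cK_\ell$. Let $B$ be a minimizer, let $M$ solve $M^{-1}=B-i\eta-\cK[M]$ with $\Im M>0$, and let $W=\Im M$. Put
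\[
\rho_0=\frac{e^{\theta(A-B)}}{\tr e^{\theta(A-B)}},\qquad \rho=\frac{W}{\pi\theta(r-N(B,\cK))}.
\]
By \eqref{eq:dN}, stationarity in $B$ reads $-\theta\rho_0+\theta\rho+\kappa B=0$. Hence
\begin{equation}\label{eq:stat}
\rho=\rho_0+O(\sqrt\kappa),\qquad \tr\rho=1+O(\sqrt\kappa).
\end{equation}

Let $\chi$ be a symmetric random sign independent of $\zeta$. Define
\[
\Gamma=\cK[M\alpha M]-\cT[M],\qquad H=\Re\Gamma-\chi\Im\Gamma,\qquad \beta=\alpha-H .
\]
The Hermitian matrices $H$ and $\beta$ have mean zero, and they are $O(1)$ because $\|M\|\le1/\eps$. We use $B+h\beta$ as a competitor in the definition of $V_{\ell+1}$. In the rest of this step, $\E$ averages over $\zeta$ and $\chi$.

We first expand the denominator of $f$. Let $\delta N=N(B+h\beta,\cK_{\ell+1})-N(B,\cK)$. By \eqref{eq:incr} and \eqref{eq:dN},
\[
\frac{\delta N}{r-N(B,\cK)}=h\theta b+O_\kappa(h^2),\qquad b:=\tr\rho\big(\beta-\cT[\Re M]\big).
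\]
In $\pi\E\,\delta N$ the terms of order $h$ vanish. By Lemma \ref{lem:key}, the second derivative in the direction $(\beta,\cT)$ contributes
\[
h^2\,\E\Big(-\tfrac12\Im\tr(M\alpha M\alpha)+\Re\tr\big(W\cT[M\alpha M]\big)\Big).
\]
By \eqref{eq:dN}, the term of order $h^2$ in $\cK_{\ell+1}$ contributes
\[
h^2\Big(\tfrac12\E\Im\tr(M\alpha M\alpha)-2\eps\eps'\tr(W\Re M)\Big).
\]
The first terms of these two expressions cancel. We bound the other two by \eqref{eq:third2} and $\|M\|\le1/\eps$, and find
\begin{equation}\label{eq:drift}
\frac{\E\,\delta N}{r-N(B,\cK)}\le h^2\theta(\Lambda+2|\eps'|)\tr\rho+O_\kappa(h^3).
\end{equation}

In the numerator of $f$, the matrix $A-B$ changes by $hH+h^2\alpha_2+O(h^3)$. For Hermitian $G$, the second derivative of $s\mapsto\tr e^{G+sH}$ at $0$ is at most $\tr(e^GH^2)$, because the logarithmic mean is at most the arithmetic mean. The last factor of $f$ is multiplied by $1+h\kappa\tr(B\beta)+O(\kappa h^2)$. Multiplying the three expansions and using \eqref{eq:stat} and \eqref{eq:drift}, we get
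\[
\frac{\E V_{\ell+1}}{V_\ell}\le1+h^2\theta(\Lambda+2|\eps'|)
+h^2\theta^2\,\E\Big(\tfrac12\tr\rho H^2+b\tr\rho H+b^2\Big)+O(\sqrt\kappa\,h^2)+O_\kappa(h^3).
\]

It remains to bound the last expectation. By Lemmas \ref{lem:second} and \ref{lem:third},
\[
\E\tr\rho H^2=\tfrac12\E\big(\|\Gamma\rho^{1/2}\|_F^2+\|\Gamma^*\rho^{1/2}\|_F^2\big)\le(2\eps+\Lambda)^2\tr\rho .
\]
Next, $b=\tr\rho\alpha-\tr\rho H-\Re\tr\rho\cT[M]$. The first term has $L^2$ norm at most $\|\cC\|^{1/2}\|\rho\|_F\le\eps\tr\rho$. By the Cauchy--Schwarz inequality, the preceding display and \eqref{eq:third1}, the other two have $L^2$ norms at most $(2\eps+\Lambda)\tr\rho$ and $\Lambda\tr\rho$. The expectation is therefore at most $(2+6+9)(\eps+\Lambda)^2+O(\sqrt\kappa)$. This proves \eqref{eq:step}.

\subsubsection{Completing the proof}

Choose first $\kappa$ and then $h$ small enough. Iterating \eqref{eq:step} gives $\E(V_{\ell_*}\mathbf 1_{\mathcal E})\le e^\Theta V_0$, where
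\[
\Theta=17\theta^2\int_0^{s_*}(\eps(s)+\Lambda)^2\,ds+\theta\Lambda s_*+2\theta\eps_0+1 .
\]
Consequently
\begin{equation}\label{eq:markov}
\Prob\big(\mathcal E\cap\{V_{\ell_*}>e^{\Theta+3t}V_0\}\big)\le e^{-3t}.
\end{equation}

We now estimate $V$ at the two ends of the chain, using Lemma \ref{lem:free}. By the choice of $\eta$, the integrand in \eqref{eq:N} is within $1/(2\pi d)$ of $\mathbf 1_{\{y>0\}}$ when $|y|\ge\eps_0$.

Let $\gamma_j=\gamma(j-\frac12)$. The free models of $(A_0,\cC_0)$ and $(A_0,\cK_0)$ differ by an operator of norm $2\eps_0$. So, for $B=A_0-\gamma_j-3\eps_0$, the measure $\mu_{B,\cK_0}$ gives mass at most $(j-\frac12)/d$ to $(-\eps_0,\infty)$. Hence $r-N(B,\cK_0)\ge\frac14-\frac1{2\pi}>\frac1{12}$, and for small $\kappa$,
\begin{equation}\label{eq:V0}
V_0\le13d\,e^{\theta(\gamma_j+3\eps_0)} .
\end{equation}

On $\mathcal E'$ we have $\|\cK_{\ell_*}[I]\|\le2\eps_0^2$, so the free model of $(A_{\ell_*},\cK_{\ell_*})$ is within $(1+2\sqrt2)\eps_0\le4\eps_0$ of $X$ in norm. For $y=\lambda_j(X)-5\eps_0$, the measure $\mu_{A_{\ell_*}-y,\cK_{\ell_*}}$ therefore gives mass at least $j/d$ to $[\eps_0,\infty)$. Thus $N(A_{\ell_*}-y,\cK_{\ell_*})\ge j-\frac1{2\pi}>r$, and \eqref{eq:Vlow} yields
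\begin{equation}\label{eq:Vend}
V_{\ell_*}\ge d^{-1}e^{\theta(\lambda_j(X)-5\eps_0)} .
\end{equation}

By \eqref{eq:markov}--\eqref{eq:Vend}, on $\mathcal E\cap\mathcal E'$ and outside an event of probability $e^{-3t}$,
\[
\lambda_j(X)-\gamma_j\le8\eps_0+\theta^{-1}\big(\Theta+3t+\log(13d^2)\big).
\]
Put $w=D^5(v+L\sqrt{t\log t})$ and take $\theta=\sqrt t/w$. By \eqref{eq:par}, we have $\int_0^{s_*}(\eps+\Lambda)^2\le Cw^2$ and $\eps_0+\Lambda s_*\le Cw\sqrt t$. The right side above is therefore at most $Cw\sqrt t$.

We apply this to every $j$, and to $-X$ as well as $X$, with common values of $\kappa$ and $h$. The events $\mathcal E$ and $\mathcal E'$ are the same in all cases. By Lemma \ref{lem:short}, $\gamma$ varies by at most $9Dv$ on each interval $(j-1,j)$. Hence $\Delta(X)\le Cw\sqrt t$ outside an event of probability at most $2e^{-2t}+2de^{-3t}\le e^{-t}$. \qed

\subsection{Proof of Theorem \ref{thm:lin}}

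Let $X$ be the matrix \eqref{eq:dil}. The numbers $\sqrt{\lambda_j(S_n)}$ and $\sqrt{\gamma_n(u)}$ are the positive parts of $\lambda_j(X)$ and $\gamma(u)$, so $\Delta_n\le\Delta(X)$.

Write $\cX(z)$ for the matrix \eqref{eq:dil} formed from $\sum_kz_kP_k$. If the $z_k$ are centered with $\E|z_k|^2\le a^2$, then (c) and duality show that the summands of $\cX(z)$ satisfy
\begin{equation}\label{eq:vdil}
\Big\|\sum_k\Cov Z_k\Big\|\le2c_0^2a^2/n .
\end{equation}
If the $z_k$ are also independent, then
\begin{equation}\label{eq:sdil}
\|\E\cX(z)^2\|\le d\,\|\Cov\cX(z)\|\le Ca^2 .
\end{equation}
The numbers $w_k=\|P_k\|_F$ satisfy $w_k\le c_0$ and $\sum_kw_k^2\le c_0^2pn$. By \eqref{eq:pert}, discarding a set of indices with $\sum w_k^2\le n^{-10}$ changes $\Delta(X)$ by $O(n^{-1})$ outside an event of probability $O(n^{-2})$. We may therefore assume that the sum is finite.

\subsubsection{Truncation and centering}

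Fix $\delta>0$ and put $\tau=n^{1/q}$ and $\omega=\delta n^{2/q}$. For large $n$ we have $\omega>c_0\tau$. Write $x_k=x_k'+x_k''+x_k'''$, where the three terms are obtained by centering
\[
x_k\mathbf 1\{|x_k|\le\tau\},\qquad x_k\mathbf 1\{|x_k|>\tau,\ w_k|x_k|\le\omega\},\qquad x_k\mathbf 1\{w_k|x_k|>\omega\}.
\]
Let $\varphi(y)=\sup_{y'\ge y}y'^q\Prob(|x|>y')$, which tends to $0$. Both $x_k''$ and $x_k-x_k'$ have variance at most $C\tau^{2-q}=Cn^{2/q-1}$. With $X'=\E X+\cX(x')$, the bounds \eqref{eq:pert} and \eqref{eq:sdil} give
\[
\Delta(X)\le\Delta(X')+\|\cX(x'')\|+\|\cX(x''')\|+Cn^{1/q-1/2}.
\]

Theorem \ref{thm:main} applies to $X'$ with $D=1$, $v=Cn^{-1/2}$, $L=C\tau n^{-1/2}$ and $t=3\log n$. It gives $\Delta(X')\le Cn^{1/q-1/2}(\log n)^2$ with probability at least $1-n^{-3}$.

The summands of $\cX(x'')$ have norm at most $R=2\omega/\sqrt n$, and $\|\E\cX(x'')^2\|/R^2\le C\delta^{-2}n^{-2/q}$. By Lemma \ref{lem:tropp}(ii), $\|\cX(x'')\|\le2qR$ with probability $1-O(n^{-3})$.

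Finally, if $w_k|x_k|\le\omega$ for all $k$, only the centering constants remain in $x'''$. In that case
\[
\|\cX(x''')\|\le n^{-1/2}\sum_kw_k\E|x|\mathbf 1\{w_k|x|>\omega\}
\le2n^{-1/2}\omega^{1-q}\varphi(\omega/c_0)\sum_kw_k^q=o(n^{2/q-1/2}).
\]
Together these estimates give, for large $n$,
\begin{equation}\label{eq:lin}
\Prob\big(\Delta_n>5q\delta\,n^{2/q-1/2}\big)\le\sum_k\Prob(w_k|x|>\omega)+O(n^{-2}).
\end{equation}

\subsubsection{Completing the proof}

The sum in \eqref{eq:lin} is at most $\omega^{-q}\varphi(\omega/c_0)\sum_kw_k^q\le C\delta^{-q}\varphi(\omega/c_0)$, which tends to $0$. This proves (i).

For (ii), take $q=4$. The same sum is at most
\[
\omega^{-2}\sum_kw_k^2\,\E|x|^2\mathbf 1\{|x|>\omega/c_0\}\le C\delta^{-2}n\,\E|x|^2\mathbf 1\{|x|>\delta\sqrt n/c_0\}.
\]
This is summable in $n$ when $\E|x|^6<\infty$, and the Borel--Cantelli lemma applies.

In (iii), $F_n$ is supported on $[0,4]$, so $\Delta_n>1$ as soon as one entry of $Y$ exceeds $3\sqrt n$ in modulus. Convergence in probability therefore forces $n^2\Prob(|x|>3\sqrt n)\to0$. For independent matrices, almost sure convergence forces $\sum_nn^2\Prob(|x|>3\sqrt n)<\infty$, by the second Borel--Cantelli lemma. These are the two stated conditions. \qed

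\subsection{Proof of Theorem \ref{thm:nonlin}}

Let $r=\lceil3c_0\log n\rceil$, $\tau=n^{2/q}\sqrt{\log n}$ and $\tilde x_k=\E(x_k\mid\xi_l:|l-k|_\infty\le r)$. Let $x_k'$ be obtained by centering $\tilde x_k\mathbf 1\{|\tilde x_k|\le\tau\}$, and put $X'=\E X+\cX(x')$. By (e) and Jensen's inequality, $\E|x_k-x_k'|^2\le C(n^{-6}+\tau^{2-q})$. Hence, by (c),
\[
\E\|X-X'\|_F^2\le Cn(n^{-6}+\tau^{2-q})\le Cn^{4/q-1}.
\]
By \eqref{eq:pert}, $|\Delta(X)-\Delta(X')|=O_{\Prob}(n^{2/q-1/2})$.

The matrix $X'$ satisfies (a) with $D=(2r+1)^2$. By \eqref{eq:vdil}, it satisfies (b) with $v=Cn^{-1/2}$ and $L=C\tau n^{-1/2}$. Theorem \ref{thm:main} with $t=3\log n$ gives
\[
\Delta(X')\le Cn^{2/q-1/2}(\log n)^{23/2}\sqrt{\log\log n}
\]
with probability at least $1-n^{-3}$. Since $\Delta_n\le\Delta(X)$, the theorem follows. \qed

\section{List of auxiliary lemmas}\label{sec:lemmas}

\subsection{Key lemmas and their proofs}

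In this subsection $\eta>0$ is arbitrary, $B\in\HH$, $\cK\ge0$, and $N$ is given by \eqref{eq:N}. We write $M$ for the solution of $M^{-1}=B-i\eta-\cK[M]$ with $\Im M>0$, and we put $U=\Re M$ and $W=\Im M$.

\begin{lemma}\label{lem:M}
We have
\begin{equation}\label{eq:ward}
W=M(\eta+\cK[W])M^*=M^*(\eta+\cK[W])M .
\end{equation}
If $\cK\ge\eps^2I\otimes I$, then $\|M\|\le1/\eps$. The map $\cJ(Q)=M^{-1}QM^{-1}-\cK[Q]$ is invertible. The functions $M$ and $N$ extend real analytically to a neighbourhood of $(B,\cK)$, and
\begin{equation}\label{eq:Nform}
\pi N=\pi d-\Im\tr\log M+\tr(U\cK[W]).
\end{equation}
The derivative of $N$ in a direction $(\beta,\cT)$ is given by
\begin{equation}\label{eq:dN}
\pi N'=\Im\tr\big(M\beta-\tfrac12M\cT[M]\big)=\tr W(\beta-\cT[U]).
\end{equation}
\end{lemma}

\begin{proof}
Taking imaginary parts in the equation for $M$ gives \eqref{eq:ward}.

If $\cK\ge\eps^2I\otimes I$, then $\cK[W]\ge\eps^2W$, so $W\ge\eps^2M^*WM$ and $W\ge\eps^2MWM^*$. Choose unit vectors with $Mx=\|M\|y$ and $M^*y=\|M\|x$. Then $x^*Wx\ge\eps^2\|M\|^2y^*Wy\ge\eps^4\|M\|^4x^*Wx$, and so $\eps\|M\|\le1$.

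Write $\cK=\sum_lA_l\otimes A_l$, and put $E_l=W^{-1/2}MA_lW^{1/2}$ and $\tilde E_l=W^{-1/2}M^*A_lW^{1/2}$. By \eqref{eq:ward}, $\sum_lE_lE_l^*<I$ and $\sum_l\tilde E_l\tilde E_l^*<I$. Also
\[
W^{-1/2}M\cK[Q]MW^{-1/2}=\sum_lE_l\,(W^{-1/2}QW^{-1/2})\,\tilde E_l^* .
\]
Thus $Q\mapsto M\cK[Q]M$ is a strict contraction for the norm $\|W^{-1/2}QW^{-1/2}\|$, and $\cJ$ is invertible. The implicit function theorem gives the analytic extension of $M$, with derivative
\begin{equation}\label{eq:dM}
M'=-\cJ^{-1}(\beta-\cT[M]).
\end{equation}

The spectrum of $M$ lies in $\mathbb C^+$, and we use the principal logarithm. Let $\Phi=-\tr\log M+\frac12\tr M\cK[M]$. Then
\[
\Phi'=\tr M(\beta-\cT[M]-\cK[M'])+\tr M\cK[M']+\tfrac12\tr M\cT[M]=\tr\big(M\beta-\tfrac12M\cT[M]\big).
\]
Along the line $B+y$, $y\in\mathbb R$, both $\pi N$ and $\pi d+\Im\Phi$ have derivative $\tr W$ and tend to $\pi d$ as $y\to+\infty$. They are therefore equal. This proves \eqref{eq:Nform} and \eqref{eq:dN}.
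\end{proof}

\begin{lemma}\label{lem:key}
Let $\alpha\in\HH$, let $\cT$ be a symmetric operator on $\HH$, and let $\chi$ be a symmetric random sign. Put
\[
\Gamma=\cK[M\alpha M]-\cT[M],\qquad \beta=\alpha-\Re\Gamma+\chi\Im\Gamma .
\]
Then
\[
\pi\,\E_\chi\frac{d^2}{ds^2}N(B+s\beta,\cK+s\cT)\Big|_{s=0}=-\Im\tr(M\alpha M\alpha)+2\Re\tr\big(W\cT[M\alpha M]\big).
\]
\end{lemma}

\begin{proof}
Let $P=\beta-\cT[M]$. Differentiating \eqref{eq:dN} and using \eqref{eq:dM} gives $\pi N''=-\Im\tr(P\cJ^{-1}P)$.

Put $Q=M\alpha M$. Then $\cJ(Q)=\alpha-\cK[Q]$, so $\alpha-\cT[M]=\cJ(Q)+\Gamma$ and
\[
P=\cJ(Q)+(i+\chi)\Im\Gamma .
\]
The map $\cJ$ is symmetric for the bilinear form $\tr(Q_1Q_2)$. Since $\E(i+\chi)=i$ and $\E(i+\chi)^2=0$, the only term that contains $\cJ^{-1}$ disappears on averaging:
\[
\E_\chi\tr(P\cJ^{-1}P)=\tr Q\big(\cJ(Q)+2i\Im\Gamma\big).
\]
Now $2i\Im\Gamma=\cK[Q]-\cK[Q^*]-2i\cT[W]$, so the right side equals
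\[
\tr(Q\alpha)-\tr(Q\cK[Q^*])-2i\tr(W\cT[Q]).
\]
The middle term is real. Taking imaginary parts finishes the proof.
\end{proof}

In the next two lemmas we assume (a) and (b), with $\|Z_a\|_F\le L$ everywhere. We let $\nu$ be any product measure, $\alpha$ and $\cT$ be given by \eqref{eq:aT}, $\cC=\Cov_\nu X$ and $\cK=\cC+\eps^2I\otimes I$ with $\eps>0$. The matrix $\rho$ is a positive multiple of $W$. By \eqref{eq:ward},
\begin{equation}\label{eq:ward2}
\eps^2M\rho M^*\le\rho,\qquad \nu\big(\|M\bar X\rho^{1/2}\|_F^2\big)=\tr(M\cC[\rho]M^*)\le\tr\rho ,
\end{equation}
and the same holds with $M$ and $M^*$ interchanged.

\begin{lemma}\label{lem:second}
If $\|\cC\|\le\eps^2$, then $\nu\big(\|\cK[M\alpha M]\rho^{1/2}\|_F^2\big)\le4\eps^2\tr\rho$. The same holds with $M^*$ in place of $M$.
\end{lemma}

\begin{proof}
We have $\cK[M\alpha M]=\eps^2M\alpha M+\cC[M\alpha M]$. Since $\Cov_\nu\alpha\le\cC$, the two parts of \eqref{eq:ward2} give
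\[
\eps^4\,\nu\big(\|M\alpha M\rho^{1/2}\|_F^2\big)\le\eps^2\tr(M\cC[\rho]M^*)\le\eps^2\tr\rho .
\]
For the other term, write $\cC=\sum_lA_l\otimes A_l$ and $Q_l=MA_l\rho^{1/2}$, so that $\sum_l\|Q_l\|_F^2\le\tr\rho$. The complex linear map $\mathcal L(P)=\sum_lA_lMPQ_l$ sends $\alpha$ to $\cC[M\alpha M]\rho^{1/2}$. Its squared Hilbert--Schmidt norm, computed on the matrix units, is
\[
\sum_{b,c}\Big\|\sum_l(Q_l)_{bc}A_lM\Big\|_F^2\le\|M\|^2\|\cC\|\sum_l\|Q_l\|_F^2\le\tr\rho .
\]
An orthonormal basis of $\HH$ is also a complex orthonormal basis of the space of all matrices. Hence $\nu(\|\mathcal L(\alpha)\|_F^2)\le\|\Cov_\nu\alpha\|\tr\rho\le\eps^2\tr\rho$. The triangle inequality concludes the proof, which applies without change to $M^*$.
\end{proof}

\begin{lemma}\label{lem:third}
With $\Lambda=2D^5L$,
\begin{align}
\nu\big(\|\cT[M]\rho^{1/2}\|_F^2\big)&\le\Lambda^2\tr\rho,\label{eq:third1}\\
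\big|\nu\big(\tr\rho\,\cT[M\alpha M]\big)\big|&\le\Lambda\tr\rho .\label{eq:third2}
\end{align}
The same holds with $M^*$ in place of $M$.
\end{lemma}

\begin{proof}
We discard any variable that occurs in no $I_a$. Let $\mathcal A_k$ be the set of $a$ such that $I_a$ meets some $I_b$ containing $k$, and let $\mathcal B_k=\bigcup_{a\in\mathcal A_k}I_a$. Then $|\mathcal A_k|\le D^3$, $|\mathcal B_k|\le D^4$ and $k\in\mathcal B_k$. Also $l\in\mathcal B_k$ if and only if $k\in\mathcal B_l$. With $\bar Z_a=Z_a-\nu(Z_a)$, define
\[
X_k=\sum_{a\in\mathcal A_k}\bar Z_a,\qquad \hat X_k=\nu\big(\bar X\mid\xi_l:l\in\mathcal B_k\big),\qquad \alpha_k=\Pi_k\bar X .
\]
We have $\|X_k\|\le2D^3L$ and $\|\alpha_k\|\le2DL$. A nonempty set of coordinates is contained in at most $D^4$ of the sets $\mathcal B_k$. The Hoeffding decomposition of the centered function $M\bar X\rho^{1/2}$ and \eqref{eq:ward2} therefore give
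\begin{equation}\label{eq:loc}
\sum_k\nu\big(\|M\hat X_k\rho^{1/2}\|_F^2\big)\le D^4\tr\rho ,
\end{equation}
and likewise for $M^*$.

If $a\notin\mathcal A_k$ and $g$ is a bounded scalar function of the variables in a single $I_b$, then $\Pi_k(\bar Z_ag)=0$. Indeed, $k\notin I_a$. If $k\notin I_b$, the product does not depend on $\xi_k$. If $k\in I_b$, then $I_a\cap I_b=\emptyset$, and the centered factor $\bar Z_a$ is independent of $(g,\xi_k)$.

The entries of $\bar X$ and of $\hat X_k$ are sums of such functions $g$. Moreover, $X_k$ and $\hat X_k$ depend only on the variables in $\mathcal B_k$. Using these two facts alternately, we get the following identities between arrays of products of entries:
\begin{equation}\label{eq:chain}
\Pi_k(\bar X\otimes\bar X)=\Pi_k(X_k\otimes\bar X)=\Pi_k(X_k\otimes\hat X_k)=\Pi_k(\bar X\otimes\hat X_k)=\Pi_k(\hat X_k\otimes\hat X_k).
\end{equation}

By the third expression in \eqref{eq:chain}, $\cT[M]=\sum_k\Pi_k(X_kM\hat X_k)$. Orthogonality of the $\Pi_k$ and \eqref{eq:loc} give
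\[
\nu\big(\|\cT[M]\rho^{1/2}\|_F^2\big)\le\sum_k\nu\big(\|X_kM\hat X_k\rho^{1/2}\|_F^2\big)\le4D^{10}L^2\tr\rho .
\]
By the last expression in \eqref{eq:chain}, and because $\alpha_k$ lies in the range of $\Pi_k$,
\[
\nu\big(\tr\rho\,\cT[M\alpha M]\big)=\sum_k\nu\big(\tr\rho\hat X_kM\alpha_kM\hat X_k\big).
\]
The $k$-th term has modulus at most $2DL\,\nu\big(\|M^*\hat X_k\rho^{1/2}\|_F\|M\hat X_k\rho^{1/2}\|_F\big)$. The Cauchy--Schwarz inequality and \eqref{eq:loc} give \eqref{eq:third2}.
\end{proof}

\begin{lemma}\label{lem:short}
Let $A\in\HH$, $\cK\ge0$ and $g(y)=d\cdot\mu_{A,\cK}((y,\infty))$. For every integer $j$, the interval $\{y:\ j-1<g(y)<j\}$ has length at most $9\|\cK\|^{1/2}$. Consequently, the quantile function $\gamma$ of $\mu_{A,\cK}$ varies by at most this amount on $(j-1,j)$.
\end{lemma}

\begin{proof}
Take $B=A-y$, and write the eigenvalues of $G=W^{-1/2}UW^{-1/2}$ as $\cot\phi_a$ with $\phi_a\in(0,\pi)$. Since $M=W^{1/2}(G+i)W^{1/2}$, both $\sum_a\phi_a$ and $\Im\tr\log M$ are continuous arguments of $\det M$ on the convex set $\{\Im M>0\}$. They agree at $iI$, so they are equal. Furthermore,
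\[
\eta+\cK[W]=-\Im M^{-1}=W^{-1/2}(G^2+I)^{-1}W^{-1/2}.
\]
Together with \eqref{eq:Nform}, this gives
\[
N+\frac\eta\pi\tr U=d-\sum_a\psi(\phi_a),\qquad \sum_a\sin^2\phi_a=\eta\tr W+\tr(W\cK[W]),
\]
where $\psi(\phi)=(\phi-\sin\phi\cos\phi)/\pi$.

Since $\psi'(\phi)=\frac2\pi\sin^2\phi$, the value $\psi(\phi)$ is within $\sin^2\phi$ of $\{0,1\}$. Diagonalizing $W$ shows that $\tr(W\cK[W])\le\|\cK\|(\tr W)^2$. Hence
\[
\operatorname{dist}\Big(N+\frac\eta\pi\tr U,\ \mathbb Z\Big)\le\eta\tr W+\|\cK\|(\tr W)^2 .
\]
Let $\eta\to0$. By the classical theorem on boundary values of Stieltjes transforms, for almost every $y$ the trace $\tr M$ has a finite limit with imaginary part $\pi|g'(y)|$, and $N\to g(y)$. Thus $\operatorname{dist}(g,\mathbb Z)^{1/2}\le\pi\|\cK\|^{1/2}|g'|$ almost everywhere. As $g$ is monotone, the length of the interval is at most
\[
\pi\|\cK\|^{1/2}\int_0^1\min(u,1-u)^{-1/2}\,du=2\sqrt2\,\pi\|\cK\|^{1/2}\le9\|\cK\|^{1/2}.\qedhere
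\]
\end{proof}

\subsection{Known lemmas}

\begin{lemma}\label{lem:free}
Let $A\in\HH$ and $\cK=\sum_lA_l\otimes A_l$, and let $(s_l)$ be free standard semicircular elements of a von Neumann algebra with a faithful normal tracial state. The free model of $(A,\cK)$ is the $d\times d$ matrix $A+\sum_lA_ls_l$ with entries in this algebra.
\begin{itemize}
\item[(i)] \textup{(\cite{HT,HRS})} Equation \eqref{eq:MDE} has a unique solution, and $d^{-1}\tr M$ is the Stieltjes transform of the spectral distribution $\mu_{A,\cK}$ of the free model. The matrix $M$ is the entrywise expectation of its resolvent.
\item[(ii)] \textup{(See \cite{BBvH})} $\|\sum_lA_ls_l\|\le2\|\sum_lA_l^2\|^{1/2}$.
\item[(iii)] \textup{(\cite{FK})} If $a\le b$ are self-adjoint elements of a tracial von Neumann algebra, then the spectral distribution of $a$ is stochastically dominated by that of $b$.
\end{itemize}
\end{lemma}

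Let $X,X'\in\HH$ be square integrable random matrices on one probability space, with the same mean. Expand $X-\E X=\sum_lg_lA_l$ and $X'-\E X=\sum_lg_lA_l'$ in a common orthonormal system of real random variables. Their free models differ by $\sum_l(A_l-A_l')s_l$. Parts (ii) and (iii) and Weyl's inequality then give
\begin{equation}\label{eq:pert}
|\Delta(X)-\Delta(X')|\le\|X-X'\|+2\|\E(X-X')^2\|^{1/2}.
\end{equation}

\begin{lemma}[Matrix Chernoff and Bennett bounds \cite{Tr12}]\label{lem:tropp}
Let $Q_a$ be finitely many independent Hermitian random matrices of dimension $d'$ with $\|Q_a\|\le R$.
\begin{itemize}
\item[(i)] If $Q_a\ge0$ and $\lambda>0$, then
$\E\tr\exp\big(\frac\lambda R\sum_aQ_a\big)\le d'\exp\big(\frac{e^\lambda-1}R\|\sum_a\E Q_a\|\big)$.
\item[(ii)] If $\E Q_a=0$ and $\|\sum_a\E Q_a^2\|\le\sigma^2$, then
$\Prob\big(\|\sum_aQ_a\|\ge y\big)\le2d'\big(\frac{e\sigma^2}{Ry}\big)^{y/R}$ for $y>0$.
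\end{itemize}
\end{lemma}

\end{document}
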